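\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{introdefn}{Definition}
\newtheorem{introque}{Question}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\F{\mathbf{F}}
\def\cK{\mathcal{K}}
\def\cU{\mathcal{U}}
\def\cL{\mathcal{L}}
\def\cZ{\mathcal{Z}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}

\title{Rank stability of elliptic curves in generic extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

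\begin{abstract}
Let $k$ be a number field and let $L/k$ be an extension of degree $n\ge 3$ whose Galois group over $\Q$ is as large as $k$ allows. We show that infinitely many elliptic curves $E/\Q$ satisfy $E(\Q)\cong\Z$ and $E(L)=E(k)$. In particular, a question of Poonen has a positive answer for every $S_n$-field. The proof is a descent along $2$-power isogenies, followed by the recent $2$-converse theorem over $\Q$.
\end{abstract}

\maketitle

\section*{Introduction}

Poonen \cite{Poonen} and Shlapentokh \cite{Shl} showed that an elliptic curve whose rank is positive and does not grow in an extension $L/k$ gives a diophantine definition of $\mathcal O_k$ in $\mathcal O_L$. This led to the following questions, the second of which is asked in \cite{Poonen}.

\begin{introque}\label{q1}
Given an extension $L/k$ of number fields, is there an elliptic curve $E/k$ with $\rank E(L)=\rank E(k)>0$?
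\end{introque}

\begin{introque}\label{q2}
Given a number field $L$, is there an elliptic curve $E/\Q$ with $\rank E(L)=\rank E(\Q)=1$?
\end{introque}

Mazur and Rubin \cite{MR} answered Question \ref{q1} for cyclic extensions of prime degree, assuming a consequence of the finiteness of Shafarevich--Tate groups. Garcia-Fritz and Pasten \cite{GP} treated certain quadratic extensions of pure cubic fields. Koymans and Pagano \cite{KP} treated enough quadratic extensions to settle Hilbert's tenth problem for rings of integers, and Alp\"oge, Bhargava, Ho and Shnidman \cite{ABHS} treated all quadratic extensions with abelian varieties in place of elliptic curves. The quadratic case was completed in \cite{Zywina}.

\begin{introthm}[Zywina]\label{zywina}
For every quadratic extension $L/k$ of number fields, there are infinitely many elliptic curves $E/k$ with $\rank E(L)=\rank E(k)=1$.
\end{introthm}

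Diophantine definitions can be composed and intersected, so special extensions suffice for Hilbert's tenth problem. No such reduction is available for the questions themselves, because the curve changes from one step to the next. We answer them for generic extensions of every degree, over every base field.

\begin{introdefn}
Let $X=\Hom(L,\overline\Q)$ and $Y=\Hom(k,\overline\Q)$, and let $X_y$ be the fiber of $X\to Y$ over $y$. Let $N$ be the normal closure of $L$ over $\Q$. We call $L/k$ \emph{generic} if the subgroup $\Gal(N/\Q)$ of $\Sym(X)$ contains
\[
\Pi:=\prod_{y\in Y}\Sym(X_y).
\]
\end{introdefn}

\begin{introthm}\label{main}
Let $L/k$ be a generic extension of number fields of degree $n\ge3$. There are elliptic curves $E/\Q$, with infinitely many distinct $j$-invariants, such that
\[
E(\Q)\cong\Z\qquad\text{and}\qquad E(L)=E(k).
\]
\end{introthm}

Taking $k=\Q$ gives the following.

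\begin{introcor}
Let $L$ be a number field of degree $n\ge3$ whose normal closure has Galois group $S_n$. Then $E(L)=E(\Q)\cong\Z$ for infinitely many elliptic curves $E/\Q$.
\end{introcor}

Write the coefficients of a monic polynomial of degree $n$ in a $\Z$-basis of $\mathcal O_k$, with indeterminate coordinates. The coefficients of its $[k:\Q]$ conjugates are algebraically independent, so the Galois group of their product contains $\Pi$. The quantitative Hilbert irreducibility theorem \cite{Cohen} and Theorem \ref{zywina} therefore give a second consequence.

\begin{introcor}
Fix a number field $k$ and $n\ge2$. Order the monic polynomials of degree $n$ over $\mathcal O_k$ by the size of their coordinates. Then $100\%$ of them define an extension $L/k$ for which Question \ref{q1} has a positive answer.
\end{introcor}

We do not answer Question \ref{q1} for extensions that are not generic. In Question \ref{q2}, some hypothesis on $L$ is expected to be necessary. Every elliptic curve over $\Q$ has root number $+1$ over $\Q(\sqrt{-1},\sqrt{17})$, and hence has even $2^\infty$-Selmer corank there by \cite{DD}.

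For an abelian variety $C$ over a number field $K$, let $\rho(C/K)$ denote the $\Z_2$-corank of its $2^\infty$-Selmer group. Our descent proves the following statement.

\begin{introthm}\label{selmer}
Let $L/k$ be generic of degree $n\ge3$. There are elliptic curves $E/\Q$, with infinitely many distinct $j$-invariants, such that $E(N)$ is torsion-free,
\[
\rho(E/\Q)=1,\qquad\text{and}\qquad \rho(E/L)=\rho(E/k).
\]
\end{introthm}

The rational point in Theorem \ref{main} comes from the next result, which is at present a preprint. It is used only in the last step, and Theorem \ref{selmer} does not depend on it.

\begin{introthm}[{\cite{OAI}}]\label{converse}
If $E/\Q$ is an elliptic curve with $\rho(E/\Q)=1$, then $\rank E(\Q)=1$.
\end{introthm}

We lower Selmer ranks by twisting by one prime at a time, following Mazur and Rubin \cite{MR}. For odd $n$ this suffices. For even $n$, the reduction modulo $2$ of the new part of $\Res_{L/\Q}E$ has a subquotient in common with $\Res_{k/\Q}E$. Selmer classes over $k$, which we do not control, can then appear in the new part.

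We deal with these classes in two ways. When $4\mid n$, we give $E$ many multiplicative primes with a particular Tamagawa number. These allow us to kill the Selmer group of one isogeny between lattice twists of $E$. When $\ord_2(n)$ is odd, we do not try to make a $2$-Selmer group vanish. We instead reduce the ranks of the two maps between the $2$-Selmer groups of a pair of dual abelian varieties, and one of the steps \emph{enlarges} a third Selmer group. The choice between two ramified Lagrangians used in that step comes from Klagsbrun, Mazur and Rubin \cite{KMR} and Yu \cite{Yu}. The role of Tamagawa ratios of submodules in descent is familiar from the work of Smith \cite{Smith}.

Section \ref{s1} introduces the lattices. Sections \ref{s2} and \ref{s3} describe the effect of twisting by one prime. In Section \ref{s4} we choose the curve and fix the parities. Sections \ref{s5} and \ref{s6} carry out the two steps of the descent, and Section \ref{s7} completes the proofs.

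\section{Preliminaries}\label{s1}

Fix a generic extension $L/k$ of degree $n\ge3$, and put
\[
G=\Gal(N/\Q),\quad m=[k:\Q],\quad c=\ord_2(n),\quad a=\lfloor c/2\rfloor,\quad b=\lceil c/2\rceil .
\]
All dimensions are over $\F_2$. We give $\Q^X$ the inner product with orthonormal basis $(e_x)_{x\in X}$.

\begin{defn}
For $j\ge0$, let $\Lambda_j$ be the set of $u\in 2^{-j}\Z^X$ such that, for every $y\in Y$,
\[
\sum_{x\in X_y}u_x=0\qquad\text{and}\qquad u_x-u_{x'}\in\Z\ \text{ for all }x,x'\in X_y.
\]
\end{defn}

Each $\Lambda_j$ is a $G$-lattice and is the orthogonal sum of $m$ blocks, one for each $y$. A block of $\Lambda_0$ is the root lattice of type $A_{n-1}$, whose discriminant group is cyclic of order $n$. For $j\le c$, the corresponding block of $\Lambda_j$ is the unique lattice between it and its dual that contains it with index $2^j$. Hence:
\begin{itemize}
\item $\Lambda_j/\Lambda_{j-1}\cong\F_2[Y]$ for $1\le j\le c$, and $\Lambda_{c+1}=\Lambda_c$;
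\item $\Lambda_a\otimes\Z_2$ and $\Lambda_b\otimes\Z_2$ are dual to each other.
\end{itemize}

\begin{lem}\label{lattice}
Put $V=\Lambda_0/2\Lambda_0$ if $c=0$, and $V=\Lambda_{b-1}/2\Lambda_b$ if $c>0$.
\begin{enumerate}
\item $V$ is an absolutely simple $G$-submodule of $\Lambda_b/2\Lambda_b$, and $\Pi$ acts trivially on the quotient.
\item $(\Lambda_b/2\Lambda_b)^\Pi=2\Lambda_{b+1}/2\Lambda_b$.
\end{enumerate}
\end{lem}

\begin{proof}
A block of $\Lambda_0/2\Lambda_0$ is the space of vectors in $\F_2^n$ with sum zero. If $c>0$, then $\Lambda_{b-1}=\Lambda_0+2\Lambda_b$. So a block of $V$ is a quotient of this space of dimension $n-2$, and must be the quotient by the constant vectors.

In either case, a nonzero element of $V\otimes\overline\F_2$ is represented by a vector $u$ with $u_x\ne u_{x'}$ for some $x,x'$ in one fiber. The transposition $\pi=(x\,x')\in\Pi$ satisfies
\begin{equation}\label{transp}
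\pi u-u=(u_{x'}-u_x)(e_x-e_{x'}),
\end{equation}
and the $G$-translates of $e_x-e_{x'}$ span $V$. The quotient in (1) is $0$ or $\F_2[Y]$. This proves (1).

Suppose $u\in\Lambda_b$ is $\Pi$-invariant modulo $2\Lambda_b$. Since $n\ge3$, the vector \eqref{transp} has a zero coordinate in the fiber of $x$. It can therefore lie in $2\Lambda_b$ only if $u_{x'}-u_x\in2\Z$. Thus $u/2\in\Lambda_{b+1}$. The other inclusion in (2) holds because $\Pi$ acts trivially on $\Lambda_{b+1}/\Lambda_b$.
\end{proof}

\begin{lem}\label{coinv}
Let $1\le j\le c$, and let $g$ be an $n$-cycle on one fiber. The $2$-primary part of the group of $g$-coinvariants of the corresponding block of $\Lambda_j$ is $\Z/2^j\Z\oplus\Z/2^{c-j}\Z$.
\end{lem}

\begin{proof}
Let $R=\Z_2[g]/(1+g+\dots+g^{n-1})$ and $z=g-1$. After tensoring with $\Z_2$, the blocks of $\Lambda_c$, $\Lambda_0$ and $\Lambda_j$ become $R$, $zR$ and $J=(z,2^{c-j})$. The determinant of $z$ on $R$ is $\pm n$, so $J/zJ$ has order $2^c$.

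The class of $z$ in $J/zJ$ is killed by $2^{c-j}$. We also have $n+\binom n2z\in z^2R\subset zJ$, and $2^{c-j}$ divides $\binom n2$. So the class of $2^{c-j}$ is killed by $2^j$. These two classes generate $J/zJ$, and comparing orders finishes the proof.
\end{proof}

Let $E/\Q$ be an elliptic curve. We write $A_j=E\otimes\Lambda_j$ for the twist of a power of $E$ by $\Lambda_j$, as in \cite{MRS}. Its $2$-adic Tate module is $T_2E\otimes\Lambda_j$. Since $\Res_{L/\Q}E$ is isogenous to $\Res_{k/\Q}E\times A_j$,
\begin{equation}\label{newpart}
\rho(E/L)-\rho(E/k)=\rho(A_j/\Q)\ \ge\ \rank E(L)-\rank E(k).
\end{equation}

\begin{defn}
Put $A=A_a$ and $A'=A_b$. The inclusions of lattices give isogenies
\[
f:A\to A',\qquad \phi:A'\to A_{b+1}.
\]
Multiplication by $2$ from $\Lambda_b$ to $\Lambda_a$ gives $f':A'\to A$, with $f'f=[2]$.
\end{defn}

If $c$ is even, then $f$ is the identity. If $c\le1$, then $\phi$ is the identity. Otherwise the respective kernel is $E[2]\otimes\F_2[Y]$. Up to an isogeny of odd degree, $A'$ is the dual of $A$.

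A superscript $d$ denotes the quadratic twist by $d$. We identify the $2$-torsion of an abelian variety with that of its quadratic twists.

\section{Selmer groups and local conditions}\label{s2}

In this section and the next we assume that $F=\Q(E[2])$ satisfies
\begin{equation}\label{disjoint}
\Gal(F/\Q)\cong S_3,\qquad F\cap N=\Q .
\end{equation}
Fix an element $\omega\in\Gal(F/\Q)$ of order $3$. By a \emph{module} we mean a $G_\Q$-module $B=E[2]\otimes P$, where $P$ is a finite $\F_2[G]$-module. Its Cartier dual is $B^*=E[2]\otimes P^\vee$. By \eqref{disjoint}, $B$ is simple, or absolutely simple, whenever $P$ is.

Let $S$ be a finite set of places of $\Q$ containing $\infty$, $2$, $3$, the primes ramified in $N$, and the primes dividing the discriminant of $E$. For a positive squarefree integer $d$, put
\[
S(d)=S\cup\{p:p\mid d\},\qquad H_d=FN\big(\sqrt{-1},\ \sqrt p: p\in S(d)\text{ finite}\big).
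\]
Suppose that $q\notin S(d)$ has Frobenius of odd order in $\Gal(H_d/\Q)$. By quadratic reciprocity, $q$ is then a square in $\Q_v$ for all $v\in S(d)$.

\begin{lem}\label{inj}
For every module $B$ we have $H^0(\Q,B)=0$, and the restriction map $H^1(\Q,B)\to\Hom_{G_\Q}(G_{H_d},B)$ is injective.
\end{lem}

\begin{proof}
The field obtained by adjoining the square roots above to $N$ is abelian over $N$ and contains the quadratic subfield of $F$. It is therefore the fixed field of a normal subgroup of order $3$ in $\Gal(H_d/\Q)$. This subgroup acts on $B$ through $\langle\omega\rangle$, without nonzero fixed vectors. So $H^i(\Gal(H_d/\Q),B)=0$ for all $i$, and inflation--restriction applies.
\end{proof}

In particular, an inclusion of modules induces an injection on $H^1(\Q,-)$.

A \emph{Selmer structure} on $B$ is a collection of subspaces $\cL_v\subset H^1(\Q_v,B)$, equal to the unramified subspace for almost all $v$. We write $\Sel(B)$ for its Selmer group, and $\Sel^q(B)$ for the group defined by omitting the condition at $q$. We give $B^*$ the structure formed by the annihilators of the $\cL_v$ under local Tate duality.

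\begin{thm}\label{pt}
Let $B$ be a module with a Selmer structure.
\begin{enumerate}
\item For every prime $q$, the spaces $\res_q\Sel^q(B)$ and $\res_q\Sel^q(B^*)$ are exact annihilators of each other.
\item $\dim\Sel(B)-\dim\Sel(B^*)=\sum_v\big(\dim\cL_v-\dim H^0(\Q_v,B)\big)$.
\end{enumerate}
\end{thm}

\begin{proof}
These are Poitou--Tate duality \cite[Theorem 2.3.4]{KS} and the Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW}. The global $H^0$ terms vanish by Lemma \ref{inj}.
\end{proof}

\begin{lem}\label{cut}
Suppose that $B$ is unramified at an odd prime $q$, that $\cL_q=H^1_{\rm ur}(\Q_q,B)$, and that $\Sel(B^*)$ surjects onto $H^1_{\rm ur}(\Q_q,B^*)$. Then $\Sel^q(B)=\Sel(B)$. If $\cL_q$ is replaced by a subspace meeting it trivially, the new Selmer group is the kernel of $\res_q$ on $\Sel(B)$.
\end{lem}

\begin{proof}
The two unramified subspaces are exact annihilators. So Theorem \ref{pt}(1) gives $\res_q\Sel^q(B)\subset\cL_q$, and both assertions follow.
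\end{proof}

For an isogeny $\theta:C\to C'$, the Kummer images of the groups $C'(\Q_v)$ form a Selmer structure on $C[\theta]$, with Selmer group $\Sel_\theta(C)$. We use the following standard facts when $C[\theta]\subset C[2]$.
\begin{itemize}
\item The local conditions for $\theta$ are the preimages of those for $[2]$.
\item The condition for $C^d$ at $v$ depends only on the class of $d$ in $\Q_v^\times/\Q_v^{\times2}$.
\item At an odd prime of good reduction, the condition is the unramified one.
\end{itemize}
Thus, for $q$ as above, passing from $d$ to $dq$ changes only the condition at $q$.

\begin{lem}\label{prob}
Let $B$ be a simple module and let $\Xi\subset H^1(\Q,B)$ have dimension $u$. The set of $\tau\in G_{H_d}$ for which the map $\Xi\to B$, $\xi\mapsto\xi(\tau)$, is not surjective has Haar measure at most $(|B|-1)2^{-u}$. For a fixed $\xi\ne0$, the set where $\xi(\tau)=0$ has measure $1/|B|\le1/4$.
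\end{lem}

\begin{proof}
By Lemma \ref{inj}, every nonzero $\xi$ maps $G_{H_d}$ onto $B$. This gives the last assertion. It also shows that for a nonzero linear form $\lambda$ on $B$, the characters $\lambda\circ\xi$ form a space of dimension $u$. Their common kernel has measure $2^{-u}$. Now sum over $\lambda$.
\end{proof}

\section{Lagrangian subspaces and primes of order three}\label{s3}

\begin{lem}\label{lag}
Let $K$ be a finite extension of $\Q_q$ with $q$ odd. Let $C/K$ be an elliptic curve with good reduction and $C[2]\subset C(K)$. In the four-dimensional space $H^1(K,C[2])$, let $\cU$ be the unramified subspace, and let $\cK_1,\cK_2$ be the Kummer images of the two ramified quadratic twists of $C$.
\begin{enumerate}
\item The planes $\cU,\cK_1,\cK_2$ are pairwise complementary.
\item If a plane $\cZ$ is its own annihilator and $\cZ\cap\cU=0$, then $\cZ$ meets $\cK_1$ or $\cK_2$ nontrivially.
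\end{enumerate}
\end{lem}

\begin{proof}
The Tate pairing is the polar form of the quadratic form of Poonen and Rains \cite{PR}. The three planes are Lagrangian for this quadratic form and meet pairwise trivially; see \cite[\S5]{KMR} and \cite[\S3]{Yu}.

The pairing identifies $\cU$ with the dual of $\cK_1$. A complement of $\cU$ is thus the graph of a bilinear form on $\cK_1$. The form is symmetric if the complement annihilates itself, and alternating if the complement is Lagrangian. Hence $\cK_2$ corresponds to $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, and $\cZ$ corresponds to a symmetric matrix $Z$. Over $\F_2$ we have $\det(Z+J)=\det Z+1$, so one of $Z$ and $Z+J$ is singular.
\end{proof}

Fix a $3$-cycle $\gamma\in\Pi$. Since $\Gal(H_d/FN)$ is a $2$-group, $(\omega,\gamma)\in\Gal(FN/\Q)$ lifts to an element $\sigma$ of order $3$ in $\Gal(H_d/\Q)$.

\begin{lem}\label{local}
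Let $q\notin S(d)$ have Frobenius $\sigma$, and let $K/\Q_q$ be the unramified cubic extension.
\begin{enumerate}
\item $H^1(\Q_q,E[2])=H^1(\Q_q,A'[\phi])=0$.
\item The maps $A[2]\xrightarrow{f}A'[f']\subset A'[2]$ induce isomorphisms on $H^1(\Q_q,-)$. These three groups are identified with $H^1(K,E[2])$, compatibly with the Tate pairings and with the Kummer conditions of every quadratic twist.
\item For $i=1,2$ there is a positive squarefree $e$, prime to $S(d)$ and a square at every place of $S(d)$, with the following property. For all modules in (1) and (2), replacing $d$ by $de$ changes no local condition away from $q$. For those in (2), it replaces $\cU$ at $q$ by the plane $\cK_i$ attached to $E^d/K$.
\end{enumerate}
\end{lem}

\begin{proof}
Frobenius acts on the modules in (1), and on their duals, through $\omega$. So the local $H^0$ and $H^2$ vanish, and hence so does $H^1$.

Let $\Lambda_\gamma$ be the $\Z_2$-lattice of vectors with sum zero supported on the three points moved by $\gamma$. For every $j$, the lattice $\Lambda_j\otimes\Z_2$ is the orthogonal sum of $\Lambda_\gamma$ and a lattice fixed by $\gamma$. The same holds for the permutation lattice $\Z_2^3$ of $K/\Q_q$. By (1), the fixed summands contribute no cohomology. Shapiro's lemma now gives the identifications in (2) and their compatibility with the pairings. They respect Kummer conditions because, for odd $q$, the Kummer image for an abelian variety $C$ is the image of $H^1(\Q_q,T_2C)$.

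For (3), the choice $e=q$ gives one of the two planes. Choose a prime $q'$ whose Frobenius in $H_d$ is a lift of $(\omega,1)$ of order $3$, and which is inert in $\Q(\sqrt q)$. This is possible because $q$ is unramified in $H_d$. Every module has trivial $H^1$ at $q'$. Since $q\equiv1\pmod 4$, the prime $q'$ is a nonsquare in $\Q_q$, hence in $K$. So $e=qq'$ gives the other plane.
\end{proof}

\begin{prop}\label{realize}
Suppose $\Sel_\phi(A'^d)=0$. Let $\psi$ be any linear map from $\Sel_2(A'^d)$ to the plane $A'[2]/(\sigma-1)A'[2]$. There is a prime $q\notin S(d)$ with Frobenius $\sigma$ such that $\res_q=\psi$, where $\cU$ is identified with this plane by evaluating cocycles at Frobenius.
\end{prop}

\begin{proof}
Put $\Xi=\Sel_2(A'^d)$ and $M=E[2]\otimes V\subset A'[2]$. Let $\Omega$ be the image of the evaluation map $G_{H_d}\to\Hom(\Xi,A'[2])$. It is a $G_\Q$-submodule. We claim that it contains $\Hom(\Xi,M)$.

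Suppose not. Since $M$ is absolutely simple, there is a nonzero $\xi\in\Xi$ on which every element of $\Omega\cap\Hom(\Xi,M)$ vanishes. Then $\xi(G_{H_d})$ is a subquotient of $\Hom(\Xi,A'[2]/M)$. By Lemma \ref{lattice}(1), the subgroup $1\times\Pi$ of $\Gal(FN/\Q)$ acts trivially on it. By Lemma \ref{lattice}(2), it lies in $A'[\phi]$. Lemma \ref{inj}, applied to $A'[2]/A'[\phi]$, shows that $\xi$ comes from $H^1(\Q,A'[\phi])$. Hence $\xi\in\Sel_\phi(A'^d)=0$, a contradiction.

The element $\sigma-1$ is invertible on $A'[2]/M$, so $M$ surjects onto $A'[2]/(\sigma-1)A'[2]$. Lift $\sigma$ to $\tilde\sigma\in G_\Q$. For $\tau\in G_{H_d}$ we have $\xi(\tau\tilde\sigma)=\xi(\tau)+\xi(\tilde\sigma)$. By the claim we can choose $\tau$ so that evaluation at $\tau\tilde\sigma$ is $\psi$. Apply the Chebotarev density theorem to $\tau\tilde\sigma$ in the finite extension of $H_d$ cut out by $\Xi$.
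\end{proof}

\section{The curve and the parities}\label{s4}

Let $S_0$ consist of $\infty$, $2$, $3$ and the primes ramified in $N$. Choose distinct primes $\ell_1,\ell_2\notin S_0$ whose Frobenius in $G$ is a transposition in $\Pi$. If $c\ge2$, also choose a set $\mathcal P$ of
\[
t=4m(|S_0|+4)+3m+2
\]
primes outside $S_0$ whose Frobenius lies in $\Pi$ and is an $n$-cycle on every fiber. If $c\le1$, let $\mathcal P$ be empty.

\begin{lem}\label{curve}
There are curves $E:y^2=x^3+\alpha x+\beta$ with $\alpha,\beta\in\Z$, having infinitely many distinct $j$-invariants, whose discriminants $\Delta$ have the following properties.
\begin{enumerate}
\item $E$ is split multiplicative at $\ell_i$, and $\ord_{\ell_i}\Delta=1$, for $i=1,2$.
\item $E$ is split multiplicative at $p$, and $\ord_p\Delta=2^a$, for $p\in\mathcal P$.
\item $\ord_p\Delta\le1$ for all $p\notin S_0\cup\mathcal P$.
\item Condition \eqref{disjoint} holds.
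\end{enumerate}
\end{lem}

\begin{proof}
Conditions (1) and (2) are open, and Tate curves satisfy them. So there are integers $\alpha,\beta_0$ and a modulus $Q$, supported on $\{3,\ell_1,\ell_2\}\cup\mathcal P$, such that they hold whenever $\beta=\beta_0+Qz$ with $z\in\Z$. We may also require the cubic to be $x^3-x+1$ modulo $3$, so that it is irreducible and $\alpha\ne0$.

The discriminant $\Delta=-16(4\alpha^3+27\beta^2)$ is quadratic in $z$. Let $p\nmid 6Q$. The congruence $\Delta\equiv0\pmod{p^2}$ has at most two solutions modulo $p^2$ if $p\nmid\alpha$, and at most $p$ solutions if $p\mid\alpha$. For $1\le z\le T$, only primes $p\ll T$ can satisfy $p^2\mid\Delta$. Those larger than a large constant $T_0$ exclude $O(T/T_0+T/\log T)$ values of $z$. The smaller ones leave a proportion bounded below independently of $T_0$. So (3) holds for infinitely many $z$, and these give infinitely many $j$-invariants.

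The field $\Q(\sqrt\Delta)$ is ramified at $\ell_1$ and $N$ is not. Hence $\Gal(F/\Q)\cong S_3$. Every nontrivial Galois subfield of $F$ contains $\sqrt\Delta$, so $F\cap N=\Q$.
\end{proof}

Fix such a curve, and let $S$ be the union of $S_0$ and the primes dividing $\Delta$.

\begin{prop}\label{parity}
There is an integer $d_0=\ell_2^{\epsilon}q_0q_1$, with $\epsilon\in\{0,1\}$ and distinct primes $q_0,q_1\notin S$, with the following property. If $d$ is a positive squarefree multiple of $d_0$ and $d/d_0$ is a square at every place of $S$, then $\rho(E^d/\Q)$ is odd, $\rho(A^d/\Q)$ is even, and $E^d(N)$ is torsion-free.
\end{prop}

\begin{proof}
Let $\epsilon_1,\epsilon_2\in\{0,1\}$. By Dirichlet's theorem we can choose $d_0=\ell_2^{\epsilon_2}q_0q_1$ to be a square at every place of $S\setminus\{\ell_1,\ell_2\}$, and a square at $\ell_i$ exactly when $\epsilon_i=0$. Let $d$ be as in the statement and let $K\in\{\Q,k,L\}$. Since $q_0$ is unramified in $K$, the integer $d$ is not a square in $K$.

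The $2$-parity conjecture holds for an elliptic curve over any quadratic extension of its field of definition \cite{DD}. Writing $w$ for the root number, we get
\[
(-1)^{\rho(E/K)+\rho(E^d/K)}=w(E/K)\,w(E^d/K).
\]
At a prime of residue characteristic at least $5$, the local root number is $-1$ for split multiplicative reduction, and $+1$ for good or nonsplit multiplicative reduction. For a ramified quadratic twist of any of these, it is the quadratic residue symbol of $-1$ \cite{Rohrlich}.

The residue symbols at the primes dividing $d$ have product $(\frac{-1}{d})^{[K:\Q]}=1$. If $\epsilon_1=1$, the reduction becomes nonsplit at the primes of odd degree above $\ell_1$, and their number is congruent to $[K:\Q]$ modulo $2$. If $\epsilon_2=1$, we lose a factor $-1$ at each prime above $\ell_2$. The numbers of such primes in $\Q$, $k$, $L$ are $1$, $m$, $mn-1$. By \eqref{newpart},
\begin{align*}
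\rho(E^d/\Q)&\equiv\rho(E/\Q)+\epsilon_1+\epsilon_2,\\
\rho(A^d/\Q)&\equiv\rho(A/\Q)+(mn-m)(\epsilon_1+\epsilon_2)+\epsilon_2\pmod 2.
\end{align*}
One choice of $(\epsilon_1,\epsilon_2)$ gives the required parities.

By \eqref{disjoint}, $E^d(N)[2]=0$. For an odd prime $p$, choose $q\in\{q_0,q_1\}$ different from $p$. Inertia at $q$ fixes $N$ and acts on $E^d[p]$ by $-1$. So $E^d(N)[p]=0$.
\end{proof}

Fix $d_0$. We call the integers $d$ in Proposition \ref{parity} \emph{admissible}.

\section{Step 1: the Selmer groups of $E$ and of $\phi$}\label{s5}

Call an admissible $d$ \emph{split} if every prime dividing $d/d_0$ splits completely in $FN$.

Suppose $c\ge2$, so that $A'[\phi]=E[2]\otimes\F_2[Y]$. Choose a composition series $0=P_0\subset\dots\subset P_h=\F_2[Y]$, and put
\[
V_i=P_i/P_{i-1},\qquad B_i=E[2]\otimes V_i .
\]
We have $h\le m$ and $\dim B_i\le2m$. Give $E[2]\otimes P_i$ the preimages of the Kummer conditions for $\phi$ on $A'^d$, and give $B_i$ the images of these. Write $\Sel(B_i,d)$ and $\Sel(B_i^*,d)$ for the resulting Selmer group and dual Selmer group. The cohomology sequences of the filtration give
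\begin{equation}\label{devissage}
\dim\Sel_\phi(A'^d)\le\sum_{i=1}^h\dim\Sel(B_i,d).
\end{equation}
If $c\le1$ we put $h=0$, and \eqref{devissage} is trivially true.

\begin{lem}\label{large}
Let $d$ be split and $1\le i\le h$. At each prime dividing $d/d_0$, the local condition on $B_i$ meets the unramified subspace trivially. Moreover
\[
\dim\Sel(B_i^*,d)\ge3m+2.
\]
\end{lem}

\begin{proof}
Let $\cL_v$ be the local condition on $B_i$, and put $\iota_v=\dim\cL_v-\dim H^0(\Q_v,B_i)$. We bound $\iota_v$ at each place.

Let $v\in S_0\cup\{\ell_1,\ell_2,q_0,q_1\}$. The local Euler characteristic formula gives $\iota_v\le2\dim B_i\le4m$. This bound is clear for $v=\infty$.

Let $q\mid d/d_0$. Over $\Q_q$ the lattices have trivial Galois action, and $\phi$ is a product of identity maps and $m$ copies of $[2]$ on $E^d$. Its local condition is $\cK\otimes\F_2[Y]$, where $\cK$ is the Kummer image of $E^d$. So $\cL_q=\cK\otimes V_i$. Lemma \ref{lag}(1) gives the first assertion and $\iota_q=0$.

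Let $p\in\mathcal P$. Here $d$ is a local square and Frobenius fixes $Y$. Over $\Q_p$, the isogeny $\phi$ is a product of $m$ copies of one isogeny $\phi_0$ with kernel $E[2]$, one for each block. The lattices are unramified at $p$, so the geometric component group of $A_j$ is $(\Z/2^a\Z)\otimes\Lambda_j$. On a finite group, the invariants and coinvariants of Frobenius have the same order. By Lemma \ref{coinv}, one block of $A_j$ therefore has Tamagawa number
\[
2^{\min(a,j)+\min(a,c-j)}\qquad(1\le j\le c).
\]
This is $2^{2a}$ for $j=b$ and $2^{2a-1}$ for $j=b+1$. For an isogeny of degree prime to $p$, the order of the cokernel on $\Q_p$-points, divided by the order of the kernel, is the Tamagawa number of the target divided by that of the source \cite[Lemma 3.8]{Schaefer}. So the Kummer image $\mathcal A$ of $\phi_0$ has dimension $\dim E(\Q_p)[2]-1$. We get $\cL_p=\mathcal A\otimes V_i$ and $\iota_p=-\dim V_i\le-1$.

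Let $p$ be any other prime. By Lemma \ref{curve}(3), the N\'eron model of $A_{b+1}^d$ has connected special fiber at $p$. Its points over $\Q_p^{\rm ur}$ form a $2$-divisible group, so the Kummer classes for $\phi$ are unramified. As a module for inertia, $E[2]\otimes P_i$ is a direct summand of $A'[\phi]$. Hence $\cL_p$ consists of unramified classes, and $\iota_p\le0$.

Theorem \ref{pt}(2) now gives $\dim\Sel(B_i^*,d)\ge t-4m(|S_0|+4)=3m+2$.
\end{proof}

\begin{thm}\label{step1}
There is an admissible $d$ with $\Sel_\phi(A'^d)=0$ and $\dim\Sel_2(E^d)\le1$.
\end{thm}

\begin{proof}
Let $d$ be split; for instance, $d=d_0$. Call $\tau\in G_{H_d}$ \emph{good} if evaluation at $\tau$ maps $\Sel(B_i^*,d)$ onto $B_i^*$ for all $i$. By Lemmas \ref{prob} and \ref{large}, the elements that are not good have measure at most $m4^m2^{-3m-2}<1/4$.

Given a good $\tau$, choose a prime $q\notin S(d)$ with Frobenius $\tau$ in the extension of $H_d$ cut out by $\Sel_2(E^d)$ and by all the groups $\Sel(B_i,d)$ and $\Sel(B_i^*,d)$. Then $dq$ is split. By Lemmas \ref{cut} and \ref{large},
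\[
\Sel(B_i,dq)=\{\xi\in\Sel(B_i,d):\xi(\tau)=0\}\qquad\text{for all }i.
\]

If some $\Sel(B_i,d)$ contains a class $\xi\ne0$, Lemma \ref{prob} provides a good $\tau$ with $\xi(\tau)\ne0$. This lowers the sum in \eqref{devissage}. Repeating, we reach a split $d$ for which the sum is zero.

Suppose now that $\dim\Sel_2(E^d)\ge2$. The elements $\tau$ for which evaluation $\Sel_2(E^d)\to E[2]$ is not surjective have measure at most $3/4$. So there is a good $\tau$ for which it is surjective. The sum in \eqref{devissage} stays zero. The Kummer structure on $E[2]$ is self-dual, so Lemmas \ref{cut} and \ref{lag}(1) give $\dim\Sel_2(E^{dq})=\dim\Sel_2(E^d)-2$. Repeating this proves the theorem.
\end{proof}

\section{Step 2: the maps between dual Selmer groups}\label{s6}

For admissible $d$, consider the subspaces
\[
I(d):=f\big(\Sel_2(A^d)\big)\ \subset\ \Sigma(d):=\Sel_{f'}(A'^d)\ \subset\ \Sel_2(A'^d),
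\]
and put
\[
s(d)=\dim I(d),\qquad r(d)=\dim\Sel_2(A'^d)-\dim\Sigma(d).
\]
If $c$ is even, the three spaces coincide and $r(d)=0$.

The Kummer structures on $A[2]$ and $A'[2]$ are dual to each other. The map $f:A[2]\to A'[2]$ is its own adjoint, so its image $A'[f']$ is a self-dual module. The Kummer condition on $A'[f']$ is both the image of the condition on $A[2]$ and the preimage of the condition on $A'[2]$. It is therefore its own annihilator.

\begin{lem}\label{bound}
We have $\rho(A^d/\Q)\le r(d)+s(d)$.
\end{lem}

\begin{proof}
For $C=A^d$ or $A'^d$, put $\mathfrak S(C)=\varprojlim_i\Sel_{2^i}(C)$. Since $C(\Q)[2]=0$, this is a free $\Z_2$-module of rank $\rho(A^d/\Q)$, and $\mathfrak S(C)/2\mathfrak S(C)$ embeds in $\Sel_2(C)$. The maps induced by $f$ and $f'$ on these free modules have product $2$. By the elementary divisor theorem, their ranks modulo $2$ add up to $\rho(A^d/\Q)$. The first rank is at most $s(d)$. The second is at most $r(d)$, because $f'$ kills $\Sigma(d)$.
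\end{proof}

\begin{prop}\label{move}
Let $d$ be admissible, with $\Sel_\phi(A'^d)=0$ and $r(d)+s(d)\ge2$. There is an admissible $d'$ such that
\[
\Sel_\phi(A'^{d'})=0,\qquad \Sel_2(E^{d'})=\Sel_2(E^d),\qquad r(d')+s(d')<r(d)+s(d).
\]
\end{prop}

\begin{proof}
Let $i=\min(s(d),2)$, so that $r(d)\ge2-i$. There is a surjective linear map $\psi$ from $\Sel_2(A'^d)$ to a plane such that
\[
\psi(I(d))=\psi(\Sigma(d))\quad\text{has dimension }i.
\]
By Proposition \ref{realize}, we may take $\psi=\res_q:\Sel_2(A'^d)\to\cU$ for a prime $q$ with Frobenius $\sigma$. We identify the local cohomology groups at $q$ as in Lemma \ref{local}(2). Let $d'=de$ be as in Lemma \ref{local}(3), with new local condition $\cK\in\{\cK_1,\cK_2\}$. Then $d'$ is admissible. By Lemma \ref{local}(1), the Selmer groups of $\phi$ and of $E$ do not change.

We first treat $A$. By Lemma \ref{cut}, we have $\Sel_2^q(A^d)=\Sel_2(A^d)$, and $\Sel_2(A^{d'})$ is the kernel of $\psi\circ f$ on this group. Thus $I(d')=I(d)\cap\ker\psi$, and
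\begin{equation}\label{e1}
s(d')=s(d)-i.
\end{equation}

Next we treat $A'$. By Theorem \ref{pt}(1), $\res_q\Sel_2^q(A'^d)$ is the annihilator of $\psi(I(d))$. This annihilator has dimension $4-i$ and contains $\cU$, so it meets $\cK$ in dimension $2-i$. The kernel of $\res_q$ is $\ker\psi$, which has codimension $2$ in $\Sel_2(A'^d)$. Hence
\begin{equation}\label{e2}
\dim\Sel_2(A'^{d'})=\dim\Sel_2(A'^d)-i.
\end{equation}

Finally, $\Sigma(d')$ contains $\Sigma(d)\cap\ker\psi$, which has codimension $i$ in $\Sigma(d)$. With \eqref{e2} this gives $r(d')\le r(d)$. If $i>0$, then \eqref{e1} finishes the proof, for either choice of $\cK$.

Suppose $i=0$, and put $\cZ=\res_q\Sel_{f'}^q(A'^d)$. The structure on $A'[f']$ is self-dual, so $\cZ$ is its own annihilator by Theorem \ref{pt}(1). Also $\cZ\cap\cU=\psi(\Sigma(d))=0$. By Lemma \ref{lag}(2), we may choose $\cK$ with $\cZ\cap\cK\ne0$. Then
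\[
\dim\Sigma(d')=\dim\Sigma(d)+\dim(\cZ\cap\cK)>\dim\Sigma(d).
\]
By \eqref{e1} and \eqref{e2}, we get $s(d')=s(d)$ and $r(d')<r(d)$.
\end{proof}

\section{Proofs of the main theorems}\label{s7}

\begin{proof}[Proof of Theorem \ref{selmer}]
Let $E$ be any curve given by Lemma \ref{curve}. Start with the twist given by Theorem \ref{step1}, and apply Proposition \ref{move} as long as $r+s\ge2$. We reach an admissible $d$ with
\[
\dim\Sel_2(E^d)\le1\qquad\text{and}\qquad r(d)+s(d)\le1.
\]
So $\rho(E^d/\Q)\le1$, and $\rho(A^d/\Q)\le1$ by Lemma \ref{bound}. By Proposition \ref{parity}, the first corank is $1$, the second is $0$, and $E^d(N)$ is torsion-free. By \eqref{newpart}, $\rho(E^d/L)=\rho(E^d/k)$. Twisting preserves the $j$-invariant, so infinitely many $j$-invariants occur.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $E$ be a curve given by Theorem \ref{selmer}. It has no rational torsion, so $E(\Q)\cong\Z$ by Theorem \ref{converse}. By \eqref{newpart}, the groups $E(L)$ and $E(k)$ have the same rank. Hence every $P\in E(L)$ has a positive multiple in $E(k)$. For $g\in\Gal(N/k)$, the point $gP-P$ is then a torsion point of $E(N)$, so it is zero. Thus $P\in E(k)$.
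\end{proof}

\end{document}
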